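\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\meff}{m_{\mathrm{eff}}}
\newcommand{\Egs}{E_{\mathrm{gs}}}
\newcommand{\EBHF}{E_{\mathrm{BHF}}}
\newcommand{\Ecl}{E_{\mathrm{cl}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rIm}{Im}
\DeclareMathOperator{\rRe}{Re}

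\begin{document}

\title{The Effective Mass of the Non-Relativistic One-Electron Pauli-Fierz Model at Strong Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The effective mass of a spinless electron in the Pauli-Fierz model is determined in the limit of strong coupling, at fixed ultraviolet cutoff $\Lambda$, with or without an infrared cutoff. For bare mass one and no infrared cutoff,
\[
\meff=(1+o(1))\,\frac{16\,\alpha\Lambda}{27\pi}\cdot\frac{\Lambda^2+90}{\Lambda^2+40}\qquad(\alpha\to\infty).
\]
This is the counterpart of the Landau-Pekar formula for the polaron. Here, however, the answer is not classical: it is strictly smaller than the electromagnetic mass $4\alpha\Lambda/(3\pi)$ given by the Abraham model and by the dipole approximation. The mass shell is shown to be a parabola with the above mass for momenta much smaller than $\alpha^{3/4}$. For much larger momenta, up to order $\alpha$, it follows the Abraham model and is reproduced by quasifree states.
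\end{abstract}

\section{Introduction}

\subsection{The Hamiltonian}

We consider one spinless electron of bare mass one, minimally coupled to the quantized radiation field in Coulomb gauge, with $\hbar=c=1$. The setting is that of Bach, Breteaux and Tzaneteas \cite{BBT}. Fix cutoffs $0\le\sigma<\Lambda<\infty$ and let $S=\{k\in\RR^3:\sigma\le|k|\le\Lambda\}$. The one-photon space is
\[
\cZ=\{f\in L^2(S;\mathbb{C}^3):\ k\cdot f(k)=0\},
\]
and $\fF$ is the symmetric Fock space over $\cZ$, with vacuum $\Omega$. We write $\omega(k)=|k|$, $H_f=d\Gamma(\omega)$ and $P_f=d\Gamma(k)$. Let $e_1,e_2,e_3$ be the standard basis of $\RR^3$ and $P_k^\perp$ the projection onto $k^\perp$. For a coupling constant $g>0$ put $G_j(k)=g|k|^{-1/2}P_k^\perp e_j$. At total momentum $p\in\RR^3$ the Hamiltonian is
\begin{equation}
H_{g,p}=\tfrac12\,\Pi^2+H_f,\qquad \Pi=P_f+a^*(G)+a(G)-p .
\end{equation}
It is the self-adjoint operator associated with the closed form
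\[
q_p(\Phi)=\tfrac12\|\Pi\Phi\|^2+\|H_f^{1/2}\Phi\|^2
\quad\text{on}\quad \cQ=\dom(H_f^{1/2})\cap\dom(|P_f|).
\]
In the normalization of \cite{F2,HS}, the fine structure constant is $\alpha=4\pi^2g^2$.

\subsection{Ground State Energy and Effective Mass}

The mass shell is the function $\Egs(g,p)=\inf\operatorname{spec}H_{g,p}$. It depends on $p$ only through $|p|$. Its curvature at the origin defines the effective mass,
\begin{equation}\label{eq:meff}
\frac1{2\meff(g)}=\lim_{p\to0}\frac{\Egs(g,p)-\Egs(g,0)}{|p|^2}.
\end{equation}
For small $g$ this quantity is well understood \cite{BCFS,FP,HS}. Much less is known outside the perturbative regime. For $\sigma=0$, Futakuchi \cite{F2} recently proved $\meff\ge\Lambda^{8/7-\varepsilon}$ for large $\Lambda$ at fixed $\alpha$. At fixed $\Lambda$ he obtained $\meff\ge(0.5865+o(1))\sqrt\alpha$ as $\alpha\to\infty$, and he lists the true rate as open. That paper gives no upper bound.

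For the Fr\"ohlich polaron, the corresponding strong coupling problem goes back to Landau and Pekar \cite{LP} and Spohn \cite{S87}. Divergence of the mass was proved by Lieb and Seiringer \cite{LS}, and the exact asymptotics by Brooks and Seiringer \cite{BS} and Brooks \cite{B}. There the limit is the mass of a classical field theory.

\subsection{Quasifree and Classical Approximations}

The Bogolubov-Hartree-Fock energy $\EBHF(g,p)\ge\Egs(g,p)$ is the infimum of $\Tr[\rho H_{g,p}]$ over quasifree density matrices $\rho$. In \cite{BBT} its minimizer and its expansion are obtained for small $g$ and $p$.

To describe the classical approximation, define
\begin{equation}
\mu_n=\frac43\int_S|k|^{2n-2}\,dk=\frac{16\pi}{3}\cdot\frac{\Lambda^{2n+1}-\sigma^{2n+1}}{2n+1},\qquad n=0,1,2,
\end{equation}
and, for $v\in\RR^3$ with $|v|<1$,
\begin{equation}\label{eq:L}
L(v)=\int_S\frac{|P_k^\perp v|^2}{|k|\,(|k|-v\cdot k)}\,dk=\frac{3\mu_0}2\sum_{n\ge1}\frac{|v|^{2n}}{4n^2-1}.
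\end{equation}
The Legendre transform
\[
\Ecl(q)=\sup_{|v|<1}\big(v\cdot q-L(v)\big)=\frac{|q|^2}{2\mu_0}+O(|q|^4)
\]
is the energy-momentum relation of a rigid classical charge without bare mass (the Abraham model). Thus $\mu_0g^2$ is the classical electromagnetic mass. The dipole approximation of $H_{g,p}$ has the effective mass $1+\mu_0g^2$; see \cite{S04} for both models.

We can now state the results. The first one makes \eqref{eq:meff} meaningful.

\begin{thm}[Arbitrary Coupling]\label{thm:all}
For every $g>0$ the limit \eqref{eq:meff} exists and $1\le\meff(g)<\infty$. For all $p\in\RR^3$,
\[
0\le\Egs(g,p)-\Egs(g,0)\le\frac{|p|^2}{2\meff(g)} .
\]
\end{thm}

The main result of this article is the following.

\begin{thm}[Effective Mass at Strong Coupling]\label{thm:main}
Let $0\le\sigma<\Lambda<\infty$. Then
\begin{equation}\label{eq:M}
\lim_{g\to\infty}\frac{\meff(g)}{g^2}=M:=\mu_0-\frac{\mu_1^2}{24\mu_1+\mu_2}.
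\end{equation}
In particular $0<M<\mu_0$. For $\sigma=0$,
\[
M=\mu_0\cdot\frac49\cdot\frac{\Lambda^2+90}{\Lambda^2+40}.
\]
\end{thm}

\begin{thm}[Mass Shell at Strong Coupling]\label{thm:shell}
Let $0\le\sigma<\Lambda<\infty$ and $g\ge1$.
\begin{enumerate}
\item There is $C<\infty$ such that
\[
\tfrac32\sqrt{\mu_1}\,g-2\Lambda\le\Egs(g,0)\le\EBHF(g,0)\le\tfrac32\sqrt{\mu_1}\,g+C\sqrt g .
\]
\item If $g\to\infty$ and $|p|=o(g^{3/2})$, then
\[
\Egs(g,p)-\Egs(g,0)=(1+o(1))\frac{|p|^2}{2Mg^2}.
\]
\item For every $R>0$ there is $C<\infty$ such that, for $|p|\le Rg^2$,
\[
-\tfrac12\le\Egs(g,p)-g^2\Ecl(p/g^2)\le\EBHF(g,p)-g^2\Ecl(p/g^2)\le C\big(g+|p|^{2/3}\big).
\]
In particular, if $g^{3/2}\ll|p|\ll g^2$, then
\[
\Egs(g,p)-\Egs(g,0)=(1+o(1))\frac{|p|^2}{2\mu_0g^2}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The mass shell thus contains two different parabolas. The limits $g\to\infty$ and $q\to0$ of $(\Egs(g,g^2q)-\Egs(g,0))/(g^2|q|^2)$ do not commute. The ratio $M/\mu_0$ decreases from $1$ to $4/9$ as $\Lambda$ grows, when $\sigma=0$.

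The mechanism is the following. The electron oscillates about a heavy centre with frequency $g\sqrt{\mu_1}$ and amplitude of order $g^{-1/2}$. When the centre moves, the magnetic self-field vanishes at the centre but its curl does not. The oscillator responds diamagnetically to this curl, with a stiffness independent of $g$, and so screens part of the field. This produces the second term in \eqref{eq:M}. For $|p|\gg g^{3/2}$ the response is negligible. We do not determine the mass shell in the crossover region $|p|\asymp g^{3/2}$, and no estimate is claimed to be uniform in $\Lambda$.
\end{rem}

\begin{rem}
Several ingredients come from earlier work. The commutator bound in Lemma~\ref{lem:K} is that of Lieb and Loss \cite{LL}. The positivity properties of the representation in Section~\ref{sec:fields}, and the inequality $\Egs(g,p)\ge\Egs(g,0)$, are found in Hiroshima \cite{H}. For the polaron, the parabolic bound of Theorem~\ref{thm:all} is due to Polzer \cite{P}, and \cite{BS} uses it to pass from finite momenta to the curvature. We follow that strategy. We derive the bound from the map $\Phi\mapsto|\Phi|(\Phi/|\Phi|)^n$, which appears in \cite{F1} for another purpose. Trial states of the form $e^{ip\theta}\Psi$, with $\theta$ a function of the field, are used in \cite{F2}.
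\end{rem}

\paragraph{Outline of the article}
Section~\ref{sec:fields} collects the facts about the field operators that we need, and Section~\ref{sec:all} proves Theorem~\ref{thm:all}. In Section~\ref{sec:zero} we find the energy and the structure of approximate ground states at $p=0$. The two halves of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}. Section~\ref{sec:qf} treats large momenta with quasifree states. Constants $C$ never depend on $g$.

\section{Field Operators}\label{sec:fields}

\subsection{The Fast Oscillator}

Let $\fh=\{f\in\cZ: f(-k)=\overline{f(k)}\}$. This is a real Hilbert space with $\cZ=\fh\oplus i\fh$, and $\omega$ and $\partial_j:=ik_j$ act on it. For $f\in\fh$ set
\[
\bA(f)=\frac{a(\omega^{-1/2}f)+a^*(\omega^{-1/2}f)}{\sqrt2},\qquad
\bE(f)=\frac{i\big(a(\omega^{1/2}f)-a^*(\omega^{1/2}f)\big)}{\sqrt2},
\]
where the first definition requires $\omega^{-1/2}f\in\fh$. The $\bA(f)$ commute among themselves, so do the $\bE(f)$, and $i[\bA(f),\bE(f')]=\la f,f'\ra$. Conjugation by $e^{ix\cdot P_f}$ replaces $f$ by $e^{x\cdot\partial}f$.

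With $\vp_j=\sqrt2P_k^\perp e_j\in\fh$ we have $\Pi_j=P_{f,j}+g\bA(\vp_j)-p_j$ and
\begin{equation}\label{eq:phi}
\la\vp_i,\omega^{2n-2}\vp_j\ra=\mu_n\delta_{ij},\qquad\la\vp_i,\partial_l\vp_j\ra=0,\qquad\sum_j\partial_j\vp_j=0 .
\end{equation}
We write $f\perp\vp$ if $f$ is orthogonal to $\vp_1,\vp_2,\vp_3$. Define
\[
\nu=g\sqrt{\mu_1},\qquad\xi_j=\frac{\bE(\vp_j)}{g\mu_1},\qquad r_{jl}=\frac{\bE(\partial_j\vp_l)}{g\mu_1},\qquad K=H_f+2\Lambda-\frac{\nu^2}2|\xi|^2 .
\]
Then
\begin{equation}\label{eq:ccr}
i[\Pi_j,\xi_l]=\delta_{jl}+r_{jl},\qquad\sum_jr_{jj}=0 .
\end{equation}
So $\xi$ is approximately conjugate to the velocity. It is the displacement of the electron from the heavy centre. We abbreviate $\la X\ra_\Phi=\la\Phi,X\Phi\ra$.

\begin{lem}\label{lem:K}
Let $v,f\in\fh$ with $f\perp\vp$. As forms on $\cQ$,
\begin{equation}\label{eq:K}
\bA(\omega v)^2\le2\|v\|^2K,\qquad\bE(f)^2\le2\|f\|^2K .
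\end{equation}
For normalized $\Phi\in\cQ$,
\begin{align}
q_p(\Phi)+2\Lambda&=\tfrac12\|\Pi\Phi\|^2+\tfrac12\nu^2\|\xi\Phi\|^2+\la K\ra_\Phi\label{eq:split}\\
&=\tfrac32\nu+\tfrac12\|(\Pi-i\nu\xi)\Phi\|^2+\la K\ra_\Phi .\label{eq:square}
\end{align}
\end{lem}

\begin{proof}
Let $(v_n)$ be an orthonormal basis of the span of $\vp_1,\vp_2,\vp_3$ and one further vector of $\fh$. It has at most four elements. Since $\sum_n|\omega^{1/2}v_n\ra\la\omega^{1/2}v_n|\le\omega$,
\[
H_f\ge\sum_na^*(\omega^{1/2}v_n)a(\omega^{1/2}v_n)\ge\frac12\sum_n\bA(\omega v_n)^2+\frac12\sum_n\bE(v_n)^2-2\Lambda .
\]
Neither sum on the right depends on the basis. Taking $v$, respectively $f$, as the further vector gives \eqref{eq:K}. Equation \eqref{eq:split} is the definition of $K$, and \eqref{eq:square} follows from \eqref{eq:ccr}.
\end{proof}

In particular $K\ge0$, and $\bE(f)^2\le C\|f\|^2(H_f+1)$ for every $f\in\fh$.

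\subsection{The Electric Representation}

We identify $\fF$ with $L^2(Q,\bP)$ in such a way that $\Omega=1$ and the $\bE(f)$ are centred Gaussian variables with covariance $\frac12\la f,\omega f'\ra$. The following facts about this representation are standard \cite{H,Si}.

\begin{itemize}
\item[(a)] The operators $e^{i\bA(f)}$ and $e^{ix\cdot P_f}$ have the form $\Phi\mapsto u\cdot(\Phi\circ T)$, with a function $u>0$ and a transformation $T$ of $Q$.
\item[(b)] By Mehler's formula, for $t>0$ there is a probability measure $\bP_t$ on $Q\times Q$ such that
\[
2\la\Phi,(1-e^{-tH_f})\Phi\ra=\int|\Phi(\zeta)-\Phi(\zeta')|^2\,d\bP_t(\zeta,\zeta').
\]
Moreover $\|H_f^{1/2}\Phi\|^2=\frac12\int\|\omega\nabla\Phi\|^2d\bP$, where $\nabla$ is the derivation with $\nabla\bE(f)=f$.
\end{itemize}

For fixed $j$, the unitary operators
\begin{equation}\label{eq:U}
U_s=\exp\Big(ig\bA\Big(\int_0^se^{t\partial_j}\vp_j\,dt\Big)\Big)\,e^{isP_{f,j}}
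\end{equation}
are also of the form (a). A vector $\Phi\in\dom(H_f^{1/2})$ lies in $\dom(P_{f,j})$ if and only if $\|U_s\Phi-\Phi\|=O(s)$. In that case $s^{-1}(e^{-isp_j}U_s\Phi-\Phi)\to i\Pi_j\Phi$ as $s\to0$. Hence, for $p=0$, the operator $i\Pi_j$ maps real functions to real functions.

Let $z=(\bE(f_n))_n$ with $\sum_n\|f_n\|^2<\infty$. Let $F=F(z)$, where $F$ is a bounded $C^1$ function on $\ell^2$ with bounded gradient. Then $F\cQ\subset\cQ$, and the commutation relations give
\begin{equation}\label{eq:rule}
\Pi_j(F\Phi)=F\Pi_j\Phi-i(Y_jF)\Phi,\qquad\bA(f)(F\Phi)=F\bA(f)\Phi-i\la f,\nabla F\ra\Phi .
\end{equation}
Here $Y_j$ is the derivation with
\begin{equation}\label{eq:Y}
Y_j\bE(f)=g\la\vp_j,f\ra+\bE(\partial_jf).
\end{equation}
If $\Phi$ vanishes where $|z|$ is large, $F$ may also be a polynomial in finitely many components of $z$. For real $F$, $\theta$ and $\Psi$ we obtain
\begin{align}
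q_0(F\Phi)&=\rRe\,q_0(F^2\Phi,\Phi)+\frac12\int\big(|YF|^2+\|\omega\nabla F\|^2\big)|\Phi|^2\,d\bP,\label{eq:IMS}\\
q_p(e^{i\theta}\Psi)&=q_0(\Psi)+\frac12\int\big(|Y\theta-p|^2+\|\omega\nabla\theta\|^2\big)\Psi^2\,d\bP .\label{eq:phase}
\end{align}

We also use the \emph{magnetic representation}, in which the $\bA(f)$ are Gaussian variables with covariance $\frac12\la f,\omega^{-1}f'\ra$. There $\|H_f^{1/2}\Phi\|^2$ is half the mean of $\|\nabla\Phi\|^2$, where now $\nabla\bA(f)=f$. The field $A_j(x)=\bA(e^{x\cdot\partial}\vp_j)$ is almost surely smooth and divergence free, since $S$ is bounded and by \eqref{eq:phi}.

\section{Effective Mass at Arbitrary Coupling}\label{sec:all}

Put $D(p)=\Egs(g,p)-\Egs(g,0)$.

\begin{lem}\label{lem:power}
For $p\in\RR^3$ and $n\in\mathbb{N}$ we have $D(p)\ge0$ and $D(np)\le n^2D(p)$.
\end{lem}

\begin{proof}
For $a\in\mathbb{C}$ let $a^{[n]}=|a|(a/|a|)^n$, with $0^{[n]}=0$. If $\vartheta$ is the angle between $a$ and $b$, then
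\[
|a-b|^2=(|a|-|b|)^2+4|a||b|\sin^2(\vartheta/2).
\]
Since $|\sin nx|\le n|\sin x|$, this gives $(|a|-|b|)^2\le|a-b|^2$ and
\[
|a^{[n]}-b^{[n]}|^2+(n^2-1)(|a|-|b|)^2\le n^2|a-b|^2 .
\]
Let $\Phi\in\cQ$, in the electric representation. Apply both inequalities to $a=\Phi(\zeta)$, $b=\Phi(\zeta')$, integrate against $\bP_t$, divide by $t$ and let $t\to0$. Then apply them to $a=e^{-isp_j}U_s\Phi$, $b=\Phi$. By (a), $|a|=U_s|\Phi|$ and $a^{[n]}=e^{-isnp_j}U_s\Phi^{[n]}$. Integrate against $\bP$, divide by $s^2$ and let $s\to0$. It follows that $|\Phi|$ and $\Phi^{[n]}$ lie in $\cQ$, with
\[
q_0(|\Phi|)\le q_p(\Phi),\qquad q_{np}(\Phi^{[n]})+(n^2-1)\,q_0(|\Phi|)\le n^2q_p(\Phi).
\]
The three vectors have the same norm, so the claim follows by taking the infimum over $\Phi$.
\end{proof}

\begin{lem}\label{lem:classical}
For all $g$ and $p$ we have $\Egs(g,p)\ge g^2\Ecl(p/g^2)-\frac12$.
\end{lem}

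\begin{proof}
For $|v|<1$ use $\frac12\Pi^2\ge-v\cdot\Pi-\frac12$ and complete the square:
\[
H_{g,p}\ge v\cdot p-\tfrac12+d\Gamma(\omega-v\cdot k)-a^*(v\cdot G)-a(v\cdot G)\ge v\cdot p-\tfrac12-g^2L(v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The function $D$ is radial. It is continuous, because $\Egs(g,p)-\frac12|p|^2$ is a finite infimum of affine functions. Fix $p'\ne0$, let $p\to0$ in the direction of $p'$, and put $n=\lceil|p'|/|p|\rceil$. Then $np\to p'$, and by Lemma~\ref{lem:power}
\[
\frac{D(p)}{|p|^2}\ge\frac{D(np)}{|np|^2}\longrightarrow\frac{D(p')}{|p'|^2}.
\]
So the limit \eqref{eq:meff} exists and equals $\sup_{p'\neq0}D(p')/|p'|^2$. This supremum is positive by Lemma~\ref{lem:classical}. It is at most $\frac12$ by \eqref{eq:phase} with $\theta=0$, since $\Egs(g,0)$ is an infimum over real vectors.
\end{proof}

\section{Energy and States at Zero Momentum}\label{sec:zero}

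From now on $g\ge1$.

\begin{proof}[Proof of Theorem~\ref{thm:shell}, part 1]
The lower bound follows from \eqref{eq:square}. For the upper bound, let $V_0$ be the span of the $\vp_j$ and $V_1$ the span of the $\partial_l\vp_j$. These subspaces of $\fh$ are orthogonal by \eqref{eq:phi}. Let $(v_n)$ be the union of orthonormal bases of $V_0$ and $V_1$. Put $t_n=\nu$ for $v_n\in V_0$, put $t_n=\sqrt g$ for $v_n\in V_1$, and let $T=\sum_nt_n|v_n\ra\la v_n|$. The normalized vector
\[
\chi=\mathrm{const}\cdot\exp\Big(-\frac12\sum_nt_n\bA(v_n)^2\Big)\Omega
\]
is quasifree, and real in the magnetic representation. In this state the $\bA(f)$ are centred Gaussian variables with variance $\frac12\la f,(\omega+T)^{-1}f\ra$. The variance is at most $\frac12\la f,\omega^{-1}f\ra$, and for $f\in V_0\oplus V_1$ it is at most $\frac12\la f,T^{-1}f\ra$. Therefore
\[
\frac{g^2}2\sum_j\|\bA(\vp_j)\chi\|^2\le\frac{3\nu}4,\qquad
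\la H_f\ra_\chi=\frac12\sum_nt_n^2\|\bA(v_n)\chi\|^2\le\frac{3\nu}4+C\sqrt g .
\]
Next, $iP_{f,j}\chi=-\sum_nt_n\bA(v_n)\bA(\partial_jv_n)\chi$. Use $\partial_jV_0\subset V_1$ and the bound $\|XX'\|_2\le\sqrt3\|X\|_2\|X'\|_2$ for centred Gaussian variables. This gives
\[
\|P_{f,j}\chi\|\le C\big(\nu\cdot\nu^{-1/2}g^{-1/4}+\sqrt g\cdot g^{-1/4}\big)\le Cg^{1/4}.
\]
Since $P_{f,j}\chi$ is imaginary and $\bA(\vp_j)\chi$ is real, there is no cross term in $\|\Pi_j\chi\|^2$. Hence $q_0(\chi)\le\frac32\nu+C\sqrt g$.
\end{proof}

We return to the electric representation. Fix a finite set $\mathcal F\subset\fh$ containing $\vp_1,\vp_2,\vp_3$. Let $(f_n)$ be the family of all vectors
\[
(2\Lambda)^{-m}\partial_{j_1}\cdots\partial_{j_m}f,\qquad f\in\mathcal F,\quad m\ge0,\quad j_1,\dots,j_m\in\{1,2,3\},
\]
and put $Z^2=\sum_n\bE(f_n)^2$. Since $\sum_n\|f_n\|^2<\infty$, and by \eqref{eq:Y},
\begin{equation}\label{eq:Z}
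Z^2\le C(H_f+1),\qquad|Y(Z^2)|\le CZ(g+Z),\qquad\|\omega\nabla(Z^2)\|\le CZ .
\end{equation}
We denote the ground state density of the rescaled oscillator by
\[
\varrho(y)=(\sqrt{\mu_1}/\pi)^{3/2}e^{-\sqrt{\mu_1}|y|^2},\qquad y\in\RR^3 .
\]

\begin{prop}\label{prop:states}
For $g\ge1$ and $0<\varepsilon\le1$ there is a real normalized $\Psi\in\cQ$ that vanishes where $Z$ is large and satisfies $q_0(\Psi)\le\Egs(g,0)+\varepsilon$. It can be chosen so that the following statements hold as $g\to\infty$, uniformly in $\varepsilon$. The norms are those of $L^q(\Psi^2d\bP)$.
\begin{enumerate}
\item $\|Z\|_8\le C\sqrt g$.
\item If $f\perp\vp$ is a finite linear combination of the $f_n$, then $\|\bE(f)\|_4=o(\sqrt g)$.
\item If $u$ is a polynomial of degree at most four, then $\la u(\sqrt g\,\xi)\ra_\Psi\to\int u\varrho$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Write $E=\Egs(g,0)$, so that $E\le Cg$. The operator $H_{g,0}$ is real. Hence there are real normalized $\Psi_m$ with $\|(H_{g,0}-E)\Psi_m\|\to0$. Let $w=(1+Z^2/g)^2$. By \eqref{eq:Z},
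\[
|Y\log w|^2+\|\omega\nabla\log w\|^2\le Cg .
\]
For $R>1$, apply \eqref{eq:IMS} to the bounded function $w_R=w/(1+w/R)$, whose logarithm obeys the same bound. As $m\to\infty$ we get $q_0(w_R\Psi_m)\le Cg\|w_R\Psi_m\|^2+o(1)$. With \eqref{eq:Z} this yields
\[
\|Zw_R\Psi_m\|^2\le C_1g\|w_R\Psi_m\|^2+o(1),
\]
where $C_1$ does not depend on $R$ or $g$. Split the integral $\|w_R\Psi_m\|^2$ at $Z^2=2C_1g$. We find
\begin{equation}\label{eq:moment}
\limsup_{m\to\infty}\|w_R\Psi_m\|^2\le2(1+2C_1)^4 .
\end{equation}
In particular, the set $\{w\ge R\}$ has mass at most $C/R^2$ under $\Psi_m^2d\bP$ for large $m$.

Let $\beta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{eq:IMS}, for large $m$,
\[
q_0\big(\beta(w/R)\Psi_m\big)-E\,\|\beta(w/R)\Psi_m\|^2\le Cg/R^2 .
\]
Let $\Psi$ be the normalization of $\beta(w/R)\Psi_m$, with first $R$ and then $m$ large. Since $\beta(w/R)w\le3w_R$, statement 1 follows from \eqref{eq:moment}.

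2. Part 1 of Theorem~\ref{thm:shell} and \eqref{eq:square} give
\begin{equation}\label{eq:excess}
\|(\Pi-i\nu\xi)\Psi\|^2+\la K\ra_\Psi\le C\sqrt g .
\end{equation}
So $\|\bE(f)\|_2\le Cg^{1/4}$ by \eqref{eq:K}. Also $\|\bE(f)\|_8\le C\sqrt g$ by statement 1. Now interpolate.

3. Let $y=\sqrt g\,\xi$, and let $u=u(y)$ be a real polynomial of degree at most three. By \eqref{eq:rule}, \eqref{eq:excess} and statement 1,
\[
\la Y_ju\ra_\Psi=-2\rIm\la\Pi_j\Psi,u\Psi\ra=2\nu\la\xi_ju\ra_\Psi+O(g^{1/4}).
\]
On the other hand $Y_ju=\sqrt g\sum_l(\delta_{jl}+r_{jl})\,\partial u/\partial y_l$, and $\|r_{jl}\|_2\to0$. Thus
\[
2\sqrt{\mu_1}\,\la y_ju\ra_\Psi=\la\partial u/\partial y_j\ra_\Psi+o(1).
\]
Without the error term, this is the recursion that determines the moments of $\varrho$.
\end{proof}

\section{Lower Bound on the Effective Mass}\label{sec:lower}

Two explicit quantities enter both bounds. The first is the vector field
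\begin{equation}\label{eq:b}
b(y)=|y|^2e_1-y_1y-\mu_1^{-1/2}e_1 .
\end{equation}
Direct computation gives
\begin{equation}\label{eq:bnorm}
\int\varrho|b|^2=\frac3{2\mu_1},\qquad\curl\curl(\varrho e_1)=-4\mu_1\varrho\,b .
\end{equation}
The second is the number $\kappa=\mu_1/(24\mu_1+\mu_2)$. By \eqref{eq:phi}, it satisfies $M=\mu_0-\kappa\mu_1$ and
\begin{equation}\label{eq:kappa}
\|(\omega^{-1}-\kappa\omega)\vp_1\|^2+24\mu_1\kappa^2=M,\qquad\mu_1-\kappa\mu_2=24\mu_1\kappa .
\end{equation}
In particular $M>0$.

\begin{prop}\label{prop:lower}
$\liminf_{g\to\infty}\meff(g)/g^2\ge M$.
\end{prop}

\begin{proof}
Let $h=\chi(|k|)\vp_1$, with $\chi$ real and bounded and $\la\vp_1,h\ra=1$. Put $J=\la\omega^2\vp_1,h\ra$. We claim that
\begin{equation}\label{eq:claim}
\limsup_{g\to\infty}\frac{g^2}{\meff(g)}\le\|\omega h\|^2+\frac{J^2}{24\mu_1}.
\end{equation}
For $\chi=(\omega^{-2}-\kappa)/M$ we have $\la\vp_1,h\ra=1$, and the right side equals $1/M$ by \eqref{eq:kappa}. If $\sigma=0$, we replace $\omega^{-2}$ by $\min(\omega^{-2},n)$, normalize, and let $n\to\infty$. So \eqref{eq:claim} implies the proposition.

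By symmetry, $\la\vp_j,h\ra=\delta_{j1}$ and $\partial_jh\perp\vp$. Write $k=|k|\hat k$. The spherical mean of $\hat k_i\hat k_j$ is $\delta_{ij}/3$, and that of $\hat k_i\hat k_j\hat k_l\hat k_1$ is $(\delta_{ij}\delta_{l1}+\delta_{il}\delta_{j1}+\delta_{i1}\delta_{jl})/15$. Hence
\[
T_{ijl}:=\la\vp_l,\partial_i\partial_jh\ra=-\frac J{10}\big(4\delta_{ij}\delta_{l1}-\delta_{il}\delta_{j1}-\delta_{i1}\delta_{jl}\big).
\]
Decompose $\partial_i\partial_jh=\mu_1^{-1}\sum_lT_{ijl}\vp_l+h_{ij}$, with $h_{ij}\perp\vp$. Then \eqref{eq:Y} gives
\[
Y_i\bE(h)=g\delta_{i1}+\bE(\partial_ih),\qquad Y_i\bE(\partial_jh)=g\sum_lT_{ijl}\xi_l+\bE(h_{ij}).
\]
We choose the phase
\[
\theta=\frac1g\Big(\bE(h)-\sum_j\xi_j\bE(\partial_jh)\Big)+\theta_0(\xi),\qquad
\theta_0(\xi)=J\Big(\frac{\xi_1}{6\nu}-\frac{\xi_1|\xi|^2}{15}\Big).
\]
Write $\theta_{0,j}=\partial\theta_0/\partial\xi_j$. The polynomial $\theta_0$ is designed so that
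\[
\theta_{0,i}-\sum_{j,l}T_{ijl}\xi_j\xi_l=-\frac J6\Big(|\xi|^2\delta_{i1}-\xi_1\xi_i-\frac{\delta_{i1}}\nu\Big)=-\frac J{6g}\,b_i(\sqrt g\,\xi).
\]
Using $Y_i\xi_j=\delta_{ij}+r_{ij}$ and $\nabla\xi_j=\vp_j/(g\mu_1)$, we obtain
\begin{align*}
g(Y_i\theta-\delta_{i1})&=-\frac J6\,b_i(\sqrt g\,\xi)-\sum_j\Big(r_{ij}\bE(\partial_jh)+\xi_j\bE(h_{ij})-g\,r_{ij}\theta_{0,j}\Big),\\
g\nabla\theta&=h-\sum_j\Big(\xi_j\partial_jh+\frac{\bE(\partial_jh)}{g\mu_1}\vp_j-\frac{\theta_{0,j}}{\mu_1}\vp_j\Big).
\end{align*}

Take $\Psi$ from Proposition~\ref{prop:states}, with $\mathcal F=\{\vp_1,\vp_2,\vp_3,h\}$. In $L^4(\Psi^2d\bP)$,
\[
\xi=O(g^{-1/2}),\quad\theta_{0,j}=O(g^{-1}),\quad r_{ij}=o(g^{-1/2}),\quad\bE(\partial_jh),\ \bE(h_{ij})=o(g^{1/2}).
\]
So both sums over $j$ tend to zero in $L^2(\Psi^2d\bP)$. By statement 3 of that proposition and \eqref{eq:bnorm},
\[
g^2\int\big(|Y\theta-e_1|^2+\|\omega\nabla\theta\|^2\big)\Psi^2d\bP\longrightarrow\frac{J^2}{36}\cdot\frac3{2\mu_1}+\|\omega h\|^2,
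\]
uniformly in $\varepsilon$. For $s\in\RR$, insert $e^{is\theta}\Psi$ into \eqref{eq:phase} with $p=se_1$, and let $\varepsilon\to0$. This gives
\[
D(se_1)\le\frac{s^2}{2g^2}\Big(\|\omega h\|^2+\frac{J^2}{24\mu_1}+o(1)\Big),
\]
where $o(1)$ does not depend on $s$. This proves \eqref{eq:claim}.
\end{proof}

\section{Upper Bound on the Effective Mass}\label{sec:upper}

\begin{prop}\label{prop:upper}
For every $\delta>0$ there are $t_0,g_0>0$ such that
\[
D(p)\ge(1-\delta)\frac{|p|^2}{2Mg^2}\qquad\text{for }g\ge g_0\text{ and }|p|\le t_0g^{3/2}.
\]
\end{prop}

Propositions~\ref{prop:lower} and~\ref{prop:upper} prove Theorem~\ref{thm:main}. Together with Theorem~\ref{thm:all} they also prove part 2 of Theorem~\ref{thm:shell}.

By Lemma~\ref{lem:power}, it will suffice to treat $|p|$ of order $g^{3/2}$. There $D(p)$ is of order $g$, so errors of size $o(g)$ are harmless. We first compute the diamagnetic response of the oscillator to a classical field.

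\subsection{The Oscillator in a Classical Magnetic Field}

\begin{lem}\label{lem:osc}
Let $0<\delta<1$. There are $R,u_0>0$ and $W\in C_c^\infty(\{|y|<R\})$, with $W\ge0$ and $\int W=1$, that have the following property. Let $\mathbf a$ be a smooth real vector field on $\RR^3$, and put
\[
B=\curl\mathbf a,\qquad J(\mathbf a)=\int W\,(\curl B)_1,\qquad N(\mathbf a)=\sup_{|y|\le R}|\nabla B(y)| .
\]
Then, for $0\le u\le u_0$ and every normalized $\psi\in H^1_{\mathrm{loc}}(\RR^3)\cap L^2(\RR^3)$,
\[
\tfrac12\|(\nabla+i\mathbf a)\psi\|^2+\tfrac12\mu_1\|y\psi\|^2\ge\tfrac32\sqrt{\mu_1}+uJ(\mathbf a)-12\mu_1(1+\delta)u^2-\delta N(\mathbf a)^2 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:bnorm}, $\int|\curl\curl(\varrho e_1)|^2/\varrho=24\mu_1$. Let $W$ be $\varrho$ times a smooth cutoff, normalized, with the cutoff so wide that
\begin{equation}\label{eq:W}
\int\frac{|\curl\curl(We_1)|^2}{\varrho}\le24\mu_1\Big(1+\frac\delta2\Big).
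\end{equation}
In this proof, constants may depend on $\delta$. We may assume that the left side of the assertion is finite. Write $\psi=\sqrt\varrho\,F$ and $\nabla_{\mathbf a}=\nabla+i\mathbf a$, and put $d^2=\int\varrho|\nabla_{\mathbf a}F|^2$. The left side then equals $\frac32\sqrt{\mu_1}+\frac12d^2$. It suffices to show that
\begin{equation}\label{eq:J}
|J|\le\big(24\mu_1(1+\delta/2)\big)^{1/2}d+C(d^2+N^2).
\end{equation}
Indeed, \eqref{eq:J} gives
\[
uJ\le12\mu_1(1+\delta)u^2+\frac{1+\delta/2}{1+\delta}\cdot\frac{d^2}2+Cu(d^2+N^2),
\]
which is enough if $u_0$ is small.

Since $|J|\le CN$, we need to prove \eqref{eq:J} only for $d\le d_0$, with a small $d_0>0$ of our choice. The diamagnetic inequality and the Poincar\'e inequality for $\varrho$ give
\begin{equation}\label{eq:F1}
\int\varrho\,(|F|-1)^2\le Cd^2 .
\end{equation}
In the sense of distributions,
\[
\curl\rIm\big(\bar F\,\nabla_{\mathbf a}F\big)=|F|^2B+\rIm\big(\overline{\nabla_{\mathbf a}F}\times\nabla_{\mathbf a}F\big).
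\]
Test this identity with a smooth vector field $X$ compactly supported in $\{|y|<R\}$. Apply the Cauchy-Schwarz inequality, and replace $|F|$ by $1$ using \eqref{eq:F1}. With $B_{\max}=\sup_{|y|\le R}|B|$ we get
\begin{equation}\label{eq:X}
\Big|\int X\cdot B\Big|\le d\Big(\int\frac{|\curl X|^2}\varrho\Big)^{1/2}+C_X\,d\,(d+B_{\max}).
\end{equation}
First take $X=We_j$. Since $B_{\max}\le|\int WB|+CN$, we find
\[
B_{\max}\le C(d+d^2+dB_{\max}+N).
\]
Hence $B_{\max}\le C(d+N)$ if $d_0$ is small. Then take $X=\curl(We_1)$, for which $\int X\cdot B=J$. Now \eqref{eq:W} and \eqref{eq:X} give \eqref{eq:J}.
\end{proof}

\subsection{Reduction to a Classical Field}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix a small $\delta>0$, and take $R,u_0,W$ from Lemma~\ref{lem:osc}. Let $t_0=\min(1,Mu_0/\kappa)$ and $g\ge R^2$. Consider first
\[
p=g^{3/2}te_1,\qquad t_0/2\le t\le t_0 .
\]
The terms $O(\cdot)$ below may depend on $\delta$ but are uniform in $t$.

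Let $\Phi\in\cQ$ be normalized with $q_p(\Phi)\le\Egs(g,p)+1$. By Theorem~\ref{thm:all}, part 1 of Theorem~\ref{thm:shell} and Proposition~\ref{prop:lower}, we have $q_p(\Phi)=O(g)$. So $\la H_f\ra_\Phi$ and each term in \eqref{eq:split} are $O(g)$. From $g\bA(\vp_1)=p_1+\Pi_1-P_{f,1}$ and $\pm P_{f,1}\le H_f$ we get
\begin{equation}\label{eq:mean}
g^{-1/2}\la\bA(\vp_1)\ra_\Phi=t+O(g^{-1/2}).
\end{equation}

\emph{Step 1: turning $\xi$ into a position variable.}
Let $\eta\in C_c^\infty(\RR^3)$ be real and even with $\|\eta\|_2=1$. Put $\ell=g^{-3/4}$ and $\eta_\ell=\ell^{-3/2}\eta(\cdot/\ell)$. For $x\in\RR^3$ define
\[
\Phi_x=\eta_\ell(\xi-x)\Phi,\qquad\widehat\Phi(x)=e^{ix\cdot(P_f-p)}\Phi_x .
\]
Then $\widehat\Phi$ is normalized in $L^2(\RR^3;\fF)$. Let $\eta_{\ell,l}$ denote the partial derivatives of $\eta_\ell$. By \eqref{eq:ccr} and \eqref{eq:rule},
\[
\Big(\frac\partial{\partial x_j}+igA_j(x)\Big)\widehat\Phi(x)=e^{ix\cdot(P_f-p)}\Big(\eta_\ell(\xi-x)\,i\Pi_j\Phi+\sum_lr_{jl}\,\eta_{\ell,l}(\xi-x)\Phi\Big).
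\]
Here the derivative of $\eta_\ell(\xi-x)$ in $x$ has cancelled the term $\delta_{jl}$ of the commutator. By \eqref{eq:K}, $\|r_{jl}\Phi\|=O(g^{-1/2})$. So the last sum has norm $O(g^{1/4})$ in $L^2(\RR^3;\fF)$. Moreover,
\begin{equation}\label{eq:x2}
\int|x|^2\|\Phi_x\|^2dx=\|\xi\Phi\|^2+C\ell^2=O(g^{-1}).
\end{equation}
Therefore
\begin{equation}\label{eq:lab}
\tfrac12\|\Pi\Phi\|^2+\tfrac12\nu^2\|\xi\Phi\|^2\ge\tfrac12\|(\nabla_x+igA)\widehat\Phi\|^2+\tfrac12\nu^2\|x\widehat\Phi\|^2-O(g^{3/4}).
\end{equation}
Since $\int\eta\nabla\eta=0$ and $\nabla\xi_j=\vp_j/(g\mu_1)$, fact (b) and \eqref{eq:rule} also give
\begin{equation}\label{eq:avg}
\int\la K\ra_{\Phi_x}dx=\la K\ra_\Phi+O(g^{-1/2}),\qquad\int\la\bA(f)\ra_{\Phi_x}dx=\la\bA(f)\ra_\Phi .
\end{equation}

\emph{Step 2: applying Lemma~\ref{lem:osc}.}
In the magnetic representation, $\widehat\Phi$ is a function of $x$ and of a smooth classical field $A$. Substitute $y=\sqrt g\,x$ and $\mathbf a(y)=\sqrt g\,A(y/\sqrt g)$, and apply Lemma~\ref{lem:osc} for almost every $A$. For $0\le u\le u_0$, the sum of the first two terms on the right of \eqref{eq:lab} is at least
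\begin{equation}\label{eq:BO}
g\Big(\tfrac32\sqrt{\mu_1}-12\mu_1(1+\delta)u^2+u\la J(\mathbf a)\ra_{\widehat\Phi}-\delta\la N(\mathbf a)^2\ra_{\widehat\Phi}\Big).
\end{equation}

Since $R\le\sqrt g$, the Sobolev inequality gives
\[
N(\mathbf a)^2\le\frac Cg\sum_{2\le|\beta|\le4}\int_{|x'|\le1}|\partial^\beta A(x')|^2dx' .
\]
Each component of $\partial^\beta A(x')$ has the form $\bA(\omega v)$ with $\|v\|\le C$, and translations preserve $\|v\|$. So \eqref{eq:K} and \eqref{eq:avg} yield
\begin{equation}\label{eq:N}
\la N(\mathbf a)^2\ra_{\widehat\Phi}\le C_0\,g^{-1}\la K\ra_\Phi+O(g^{-1}),
\end{equation}
with $C_0$ independent of $\delta$.

Since $A$ is divergence free, $J(\mathbf a)=g^{-1/2}\bA(f_g)$, where
\[
f_g=\omega^2\int W(y)\,e^{y\cdot\partial/\sqrt g}\vp_1\,dy .
\]
We have $\la\bA(f_g)\ra_{\widehat\Phi}=\int\la\bA(e^{-x\cdot\partial}f_g)\ra_{\Phi_x}dx$ and
\[
\|\omega^{-1}(e^{-x\cdot\partial}f_g-\omega^2\vp_1)\|=O(|x|+g^{-1/2}).
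\]
By \eqref{eq:K}, replacing $e^{-x\cdot\partial}f_g$ by $\omega^2\vp_1$ changes the integral by at most a constant times
\[
\int(|x|+g^{-1/2})\,\|\Phi_x\|\,\la K\ra_{\Phi_x}^{1/2}\,dx .
\]
This is $O(1)$ by \eqref{eq:x2}, \eqref{eq:avg} and the Cauchy-Schwarz inequality. Hence
\begin{equation}\label{eq:Jmean}
\la J(\mathbf a)\ra_{\widehat\Phi}=g^{-1/2}\la\bA(\omega^2\vp_1)\ra_\Phi+O(g^{-1/2}).
\end{equation}

\emph{Step 3: optimization.}
Let $\lambda=t/M$ and $u=\kappa\lambda$, so that $u\le u_0$. Put $v=\lambda(\kappa\omega-\omega^{-1})\vp_1$. By \eqref{eq:mean} and \eqref{eq:Jmean},
\[
u\la J(\mathbf a)\ra_{\widehat\Phi}=\lambda t+g^{-1/2}\la\bA(\omega v)\ra_\Phi+O(g^{-1/2}).
\]
Write $\mathcal K=\la K\ra_\Phi/g\ge0$. By \eqref{eq:K}, $g^{-1/2}|\la\bA(\omega v)\ra_\Phi|\le\sqrt{2\mathcal K}\,\|v\|$. Combining \eqref{eq:split}, \eqref{eq:lab}, \eqref{eq:BO} and \eqref{eq:N}, we get
\begin{align*}
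\frac{\Egs(g,p)}g-\frac32\sqrt{\mu_1}
&\ge\lambda t-12\mu_1(1+\delta)u^2+(1-C_0\delta)\mathcal K-\sqrt{2\mathcal K}\,\|v\|-O(g^{-1/4})\\
&\ge\lambda t-\frac{1+C\delta}2\big(24\mu_1u^2+\|v\|^2\big)-O(g^{-1/4}),
\end{align*}
with $C$ independent of $\delta$. By \eqref{eq:kappa}, $24\mu_1u^2+\|v\|^2=\lambda^2M$. So the right side equals $(1-C\delta)t^2/(2M)-O(g^{-1/4})$. Part 1 of Theorem~\ref{thm:shell} now gives, for large $g$,
\[
\frac{D(p)}{|p|^2}\ge\frac{1-(C+1)\delta}{2Mg^2}\qquad\text{if}\quad\frac{t_0}2\le\frac{|p|}{g^{3/2}}\le t_0 .
\]

\emph{Step 4: smaller momenta.}
If $0<|p|<\frac12t_0g^{3/2}$, some integer multiple $np$ lies in the range just treated. By Lemma~\ref{lem:power}, $D(p)/|p|^2\ge D(np)/|np|^2$. Since $\delta$ was arbitrary, the proposition follows.
\end{proof}

\section{Quasifree States at Large Momentum}\label{sec:qf}

Let $f\in\cZ$ have real components. Let $P$ be the orthogonal projection onto the span of the three vectors $u_j=G_j+k_jf$. For $s\ge0$, the one-point function $f$ and the two-point functions
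\[
\gamma=\sinh^2(s)\,P,\qquad\tilde\alpha=-\sinh(s)\cosh(s)\,P
\]
define a pure quasifree state. By the formula for the energy functional in \cite[Section IV]{BBT}, its energy is
\begin{align}
&\tfrac12\big|\Tr[\gamma k]+\la f,kf\ra+2\la f,G\ra-p\big|^2+\la f,\omega f\ra+\Tr\big[(\tfrac12\omega^2+\omega)\gamma\big]\nonumber\\
&\qquad+\tfrac12\sum_j\Big(\Tr[\gamma k_j\gamma k_j]+\Tr[\tilde\alpha k_j\tilde\alpha k_j]+e^{-2s}\|u_j\|^2\Big).\label{eq:qf}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:shell}, part 3]
The lower bound is Lemma~\ref{lem:classical}. For the upper bound, choose $\sigma'>\sigma$ with $\vartheta=(\Lambda-\sigma')/(\Lambda-\sigma)\ge\frac12$. By \eqref{eq:L}, $L$ is strictly convex, $|\nabla L(v)|\ge\mu_0|v|$, and $|\nabla L(v)|\to\infty$ as $|v|\to1$. So there is a unique $v$ with $\vartheta g^2\nabla L(v)=p$. It satisfies $|v|\le C|p|/g^2$, and $|v|$ stays away from $1$ for $|p|\le Rg^2$. Take
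\[
f=\mathbf 1_{\{|k|\ge\sigma'\}}\,\frac{v\cdot G}{|k|-v\cdot k}.
\]
Differentiating \eqref{eq:L} under the integral, we find
\[
\la f,kf\ra+2\la f,G\ra=p,\qquad\la f,\omega f\ra=v\cdot p-\vartheta g^2L(v)=\vartheta g^2\Ecl\Big(\frac p{\vartheta g^2}\Big).
\]
Uniformly in $\sigma'$, we have $\|u_j-G_j\|\le Cg|v|$. The vectors $G_j/g$ are orthogonal, have equal norms, and satisfy $\la G_i,k_lG_j\ra=0$. Hence $\|Pk_lP\|\le C|v|$ for small $v$, and for the remaining $v$ this bound is trivial. With $\tau=e^{2s}\ge1$, the energy \eqref{eq:qf} is therefore at most
\[
\vartheta g^2\Ecl\Big(\frac p{\vartheta g^2}\Big)+C\Big(\frac{g^2}\tau+\tau+|v|^2\tau^2\Big).
\]
Choose $\tau=\min\{g,(g/|v|)^{2/3}\}$. The error term is then at most $C(g+g^{4/3}|v|^{2/3})$, which is at most $C(g+|p|^{2/3})$. Letting $\sigma'\to\sigma$ gives the upper bound.

Finally, if $|p|\gg g^{3/2}$, then $g+|p|^{2/3}=o(|p|^2/g^2)$. Together with part 1 and the expansion of $\Ecl$ at zero, this gives the last assertion.
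\end{proof}

\begin{thebibliography}{99}

\bibitem{BBT}
V.~Bach, S.~Breteaux, and T.~Tzaneteas.
Minimization of the energy of the non-relativistic one-electron Pauli-Fierz model over quasifree states.
arXiv:1301.0936, 2013.

\bibitem{BCFS}
V.~Bach, T.~Chen, J.~Fr\"ohlich, and I.~M. Sigal.
The renormalized electron mass in non-relativistic quantum electrodynamics.
\emph{J. Funct. Anal.}, 243:426--535, 2007.

\bibitem{B}
M.~Brooks.
Proof of the Landau-Pekar formula for the effective mass of the polaron at strong coupling.
arXiv:2409.08835, 2024.

\bibitem{BS}
M.~Brooks and R.~Seiringer.
The Fr\"ohlich polaron at strong coupling. Part II: Energy-momentum relation and effective mass.
arXiv:2211.03353, 2022.

\bibitem{FP}
J.~Fr\"ohlich and A.~Pizzo.
Renormalized electron mass in nonrelativistic QED.
\emph{Comm. Math. Phys.}, 294:439--470, 2010.

\bibitem{F1}
S.~Futakuchi.
The sharp leading asymptotics of the self-energy of the spinless Pauli-Fierz model.
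arXiv:2610.34122, 2026.

\bibitem{F2}
S.~Futakuchi.
The effective mass of the Pauli-Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization.
arXiv:2610.34125, 2026.

\bibitem{H}
F.~Hiroshima.
Fiber Hamiltonians in non-relativistic quantum electrodynamics.
\emph{J. Funct. Anal.}, 252:314--355, 2007.

\bibitem{HS}
F.~Hiroshima and H.~Spohn.
Mass renormalization in nonrelativistic QED.
arXiv:math-ph/0310043, 2003.

\bibitem{LP}
L.~D. Landau and S.~I. Pekar.
Effective mass of a polaron.
\emph{Zh. Eksp. Teor. Fiz.}, 18:419--423, 1948.

\bibitem{LL}
E.~H. Lieb and M.~Loss.
Self-energy of electrons in non-perturbative QED.
arXiv:math-ph/9908020, 1999.

\bibitem{LS}
E.~H. Lieb and R.~Seiringer.
Divergence of the effective mass of a polaron in the strong coupling limit.
arXiv:1902.04025, 2019.

\bibitem{P}
S.~Polzer.
Renewal approach for the energy-momentum relation of the Fr\"ohlich polaron.
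arXiv:2206.14425, 2022.

\bibitem{Si}
B.~Simon.
\emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}.
Princeton University Press, 1974.

\bibitem{S87}
H.~Spohn.
Effective mass of the polaron: a functional integral approach.
\emph{Ann. Physics}, 175:278--318, 1987.

\bibitem{S04}
H.~Spohn.
\emph{Dynamics of Charged Particles and Their Radiation Field}.
Cambridge University Press, 2004.

\end{thebibliography}

\end{document}
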